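\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cZ}{\mathcal Z}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathrm U}\newcommand{\SU}{\mathrm{SU}}
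\newcommand{\tU}{\widetilde{\mathrm U}}
\newcommand{\1}{\mathbf 1}\newcommand{\bz}{\mathbf z}
\newcommand{\fq}{\mathfrak q}\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\sa}{{\mathrm{sa}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The unitary representations of the\\ unitary group of a $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the strongly continuous unitary representations of the unitary group
$\U(\cA)$ of an arbitrary $C^*$-algebra. Up to a commuting factor which is central on
the identity component $\U(\cA)_0$, each of them is a direct sum of subrepresentations of
mixed tensor representations $u\mapsto\Phi(u^{\otimes p}\otimes\bar u^{\otimes q})$.
In particular, all irreducible representations are norm continuous. We parametrize the
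unitary dual of $\U(\cA)_0$ in terms of the duals of the mixed symmetric powers of $\cA$,
and show that tensor products of Schur--Weyl representations and one-dimensional
representations exhaust it exactly when $\cA$ is of type~I. Finally we determine the
indecomposable characters of $\U(\cA)$ for unital $\cA$ without finite dimensional
representations. This proves a conjecture of Enomoto and Izumi for all
$\cZ$-stable algebras, including the Jiang--Su algebra itself.\\
\textit{Mathematics Subject Classification 2020:} 22E66, 46L05, 46L10\\
\textit{Keywords and phrases:} $C^*$-algebra, unitary group, Schur--Weyl theory, character
\end{abstract}

\section{Introduction}

The \emph{unitary group} $\U(\cA)$ of a $C^*$-algebra $\cA$ consists of the unitaries of
$\cA$ if $\cA$ is unital, and of the unitaries in $\1+\cA$ otherwise. In the norm topology it
is a Banach--Lie group, whose identity component we denote by $\U(\cA)_0$. A
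\emph{representation} of a topological group will always be unitary and continuous for the
strong operator topology. It is called \emph{bounded} if it is continuous for the operator
norm. The problem of classifying the representations of $\U(\cA)$ goes back to Paterson
\cite{Pa83}. In this paper we reduce it completely to the representation theory of certain
tensor powers of $\cA$, with no separability, nuclearity or type hypothesis.

Answers have been known in a few cases. For the compact operators on $\cH$, Kirillov
\cite{Ki73} and Olshanski \cite{Ol78} proved that every representation is a direct sum of
subrepresentations of the spaces $\cH^{\otimes p}\otimes\overline\cH{}^{\otimes q}$, and
Pickrell \cite{Pi88} extended this to the separable representations of $\U(\cH)$; see also
\cite{Ne14}. For $C(X,M_n(\C))$, the bounded irreducible representations of the identity
component are, up to a scalar factor, finite tensor products of evaluation representations
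\cite{NS11,JN15}. For general $\cA$, Belti\c t\u a and Neeb attached a family of
\emph{Schur--Weyl representations} to each irreducible representation of $\cA$ \cite{BN12},
and related the representations having a bounded analytic extension to the unit ball to the
symmetric powers $S^n(\cA)$ \cite{BN15}. In \cite[Thms.~5.3, 5.8]{BN16} they described the
dual of $S^n(\cA)$ for $\cA$ of type~I, and showed that the Schur--Weyl representations miss
part of the unitary dual as soon as $\cA$ has two inequivalent irreducible representations.
These results do not say what the remaining representations are, even if one considers only
bounded ones.

We answer this question in terms of the \emph{mixed symmetric powers}
\[ S^{p,q}(\cA):=\big(\cA^{\otimes p}\otimes\overline\cA{}^{\otimes q}\big)^{S_p\times S_q}. \]
Each representation $\Phi$ of this $C^*$-algebra gives a bounded \emph{tensor representation}
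$\pi_\Phi(u)=\Phi(u^{\otimes p}\otimes\bar u^{\otimes q})$ of $\U(\cA)$. Our main result,
Theorem~\ref{structure}, asserts that every representation of $\U(\cA)$ or $\U(\cA)_0$ is a
commuting product
\[ \pi(u)=\psi(u)\,\pi_0(u), \]
where $\psi(\U(\cA)_0)$ is central and $\pi_0$ is a direct sum of subrepresentations of
tensor representations. It follows that every factor representation is bounded. In
Theorem~\ref{dual} we deduce a one-to-one parametrization of the unitary dual. If $\cA$ has
no finite dimensional representations, it reads
\[ \widehat{\U(\cA)_0}\ \cong\ \Hom(\U(\cA)_0,\T)\times\bigsqcup_{p,q\ge0}\widehat{S^{p,q}(\cA)}. \]
Tensor products of Schur--Weyl representations and one-dimensional representations exhaust
the dual if and only if $\cA$ is of type~I (Corollary~\ref{typeI}). If $\cA$ has no tracial
state, the representations of $\U(\cA)_0$ are exactly those of the single $C^*$-algebra
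$\bigoplus_{p,q}S^{p,q}(\cA)$ (Corollary~\ref{host}).

Tensor powers of factors of type II and III were studied in \cite{Nes19,EI16,BN16}.
Enomoto and Izumi \cite{EI16} also found the indecomposable characters of $\U(\cA)$ for
simple unital AF algebras and related algebras. They conjectured that, for simple unital $\cA$
(of infinite dimension), each is a product of a homomorphism into $\T$, of extremal traces,
and of their conjugates, and they left the Jiang--Su algebra $\cZ$ as an open test case.
Theorem~\ref{char} proves this for $\U(\cA)_0$ in general, and Corollary~\ref{EI} proves it
for $\U(\cA)$ when $\cA$ is $\cZ$-stable. For other simple algebras a question on a nonstable
$K$-theoretic quotient of $\U(\cA)$ remains, which we do not settle (Remark~\ref{open}).

The main difficulty is that a representation of a Banach--Lie group need not have any
differentiable vectors, while $\cA$ need not have projections or finite dimensional
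approximations. Section~\ref{sec:3} overcomes it by extending every representation, locally,
to the unitary group of $\cA^{**}$. Several known ideas enter there. We use the complex
convexity of $L^{1/2}$ \cite{DGT84} and a Rudin--Shapiro recursion of the kind found in
\cite{Fo74} to obtain a variant of the noncommutative little Grothendieck theorem (see
\cite{Pis12}). Expanders then play a role similar to that in the Kalton--Roberts theorem
\cite{KR83}. They act through the argument of Margulis and Sullivan for the uniqueness of
invariant means \cite{Ma80,Su81}, made noncommutative by the Powers--St\o rmer inequality
(cf.\ \cite{Oz04}).

Section~\ref{sec:2} introduces the representations that occur in the classification. After
the extension theorem of Section~\ref{sec:3}, we treat von Neumann algebras in
Section~\ref{sec:4}, using Olshanski's device of vectors fixed by a corner subgroup and a
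highest weight argument. The classification is assembled in Section~\ref{sec:5} and applied
to characters in Section~\ref{sec:6}.

\medskip
{\bf Basic notation.} Tensor products of $C^*$-algebras are maximal, and their
representations are nondegenerate. The conjugate algebra is $\overline\cA$, the unitization is
$\cA^1$, the self-adjoint part is $\cA_\sa$, and $|x|^2=x^*x$.
\begin{itemize}
\item $\tU(\cA)$ is the universal covering group of $\U(\cA)_0$. For a representation $\pi$
of either group and $a\in\cA_\sa$ we write $W(a)=\pi(\exp ia)$ and $W(ta)=e^{it\rho(a)}$. If
$\pi$ is bounded, $\rho$ extends to a bounded complex linear $*$-preserving Lie algebra
homomorphism on $\cA$.
\item In a von Neumann algebra $\cM$, \emph{strong} convergence means $\sigma$-strong
convergence. A representation of $\tU(\cM)$ or $\U(\cM)$ is \emph{normal} if $W$ is strongly
continuous on bounded subsets of $\cM_\sa$.
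\item $\cM$ is \emph{divisible} if it has no finite type~I summand. It then contains
$M_n(\C)$ unitally for every $n$.
\item $\tau$ is the center-valued trace on the finite part of $\cM$, extended by zero.
\end{itemize}
We use comparison theory and standard forms freely \cite{Ta}. In the standard form,
$\omega^{1/2}$ is the vector in the positive cone that represents $\omega$, and the
Powers--St\o rmer inequality is $\|\omega_1^{1/2}-\omega_2^{1/2}\|^2\le\|\omega_1-\omega_2\|$.

\tableofcontents

\section{Some examples of representations of unitary groups}\label{sec:2}

Here we describe the building blocks of the classification. Put $\cM=\cA^{**}$. Every
unitary of $\cM$ is an exponential, so $\U(\cA)_0$ is strongly dense in $\U(\cM)$ by
Kaplansky's theorem. Let $\bz\in\cM$ be the central projection for which $\bz\cM$ is
divisible and $(\1-\bz)\cM$ is finite of type~I. Then $\bz=\1$ if $\cA$ has no finite
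dimensional representations.

\begin{ex}[Tensor representations]\label{ex:tensor}
A representation of $\cA^{\otimes p}\otimes\overline\cA{}^{\otimes q}$ amounts to commuting
normal representations $\sigma_1,\dots,\sigma_p$ of $\cM$ and
$\sigma_{p+1},\dots,\sigma_{p+q}$ of $\overline\cM$. Every representation $(\Phi,\cH_\Phi)$
of $S^{p,q}(\cA)$ is contained in the restriction of such a representation. Hence
\[ \Phi(x,y):=\sigma_1(x)\cdots\sigma_p(x)\,\sigma_{p+1}(\bar y)\cdots\sigma_{p+q}(\bar y)\big|_{\cH_\Phi},
\qquad x,y\in\cM, \]
is the extension of $\Phi(x^{\otimes p}\otimes\bar y^{\otimes q})$ that is strongly
continuous on bounded sets. By polarization these operators span a weakly dense subalgebra of
$\Phi(S^{p,q}(\cA))''$. The tensor representation $\pi_\Phi(u)=\Phi(u,u)$ is a bounded normal
representation of $\U(\cM)$. We put $S^{0,0}(\cA)=\C$, and call $\Phi$ \emph{regular} if
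$\Phi(\bz,\bz)=\1$.
\end{ex}

\begin{ex}[Top parts]
For a projection $e\in\cM$, the spectrum of $\rho(2e-\1)$ in $\pi_\Phi$ is bounded above by
$p+q$, and the spectral projection for this value is $\Phi(e,\1-e)$. The ranges of all these
projections span a closed invariant subspace $\cH_\Phi^\circ$. We call the corresponding
subrepresentation $\pi_\Phi^\circ$ the \emph{top part} of $\pi_\Phi$. For the conjugation
action on $L^2$ of a II$_1$ factor, where $p=q=1$, it is the orthogonal complement of $\1$.
\end{ex}

\begin{ex}[Schur--Weyl representations]\label{ex:SW}
Let $(\sigma,\cH)$ be an irreducible representation of $\cA$. Under $\U(\cH)$, each space
$\cH^{\otimes p}\otimes\overline\cH{}^{\otimes q}$ is a finite sum of irreducible
representations, labelled by highest weights $\lambda$. Composition with $\sigma$ gives the
Schur--Weyl representations $\sigma_\lambda$ of \cite{BN12}. If
$(\sigma_1,\cH_1),\dots,(\sigma_m,\cH_m)$ are pairwise inequivalent, then
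$\bigoplus_jB(\cH_j)$ is a direct summand of $\cM$, and so
\begin{equation}\label{eq:SW}
(\sigma_1)_{\lambda_1}\otimes\cdots\otimes(\sigma_m)_{\lambda_m}
\end{equation}
is irreducible on $\U(\cA)_0$. We write $\Lambda(\cA)$ for the set of classes of
representations \eqref{eq:SW}, with $m\ge0$, in which each $\sigma_j$ is finite dimensional
and $\lambda_j$ is a nonzero partition with fewer than $\dim\sigma_j$ rows.
\end{ex}

\begin{ex}[Determinants]\label{ex:det}
Since $\tU(\cA)$ is simply connected, its one-dimensional representations are the maps
$\exp(ia)\mapsto e^{i\theta(a)}$, where $\theta$ is a bounded hermitian trace on $\cA$ (cf.\
\cite{HS84}). Those that vanish on the fundamental group form $\Hom(\U(\cA)_0,\T)$. In the
same way, $\exp(ia)\mapsto\tau(a)$ defines a homomorphism from $\tU(\cM)$ to the additive
group of the center, for any von Neumann algebra $\cM$.
\end{ex}

\section{Extension of representations to the bidual}\label{sec:3}

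This section is devoted to the following theorem. The passage to covering groups is
necessary, since determinants on $\U(\cA)_0$ need not extend to $\U(\cA^{**})$.

\begin{thm}\label{extension}
Every representation of $\tU(\cA)$ is the pullback of a unique normal representation of
$\tU(\cA^{**})$. The two representations generate the same von Neumann algebra.
\end{thm}

We first prepare three independent tools.

\subsection{Regular vectors}

\begin{lem}\label{smooth}
Let $\pi$ be a unitary representation of a group $G$, $\xi$ a unit vector and $\eps>0$. Let
$\beta\colon G\to[0,\infty)$ satisfy $\beta(\1)=0$ and
$\|\pi(g)\xi-\xi\|\le\eps(1+\beta(g))$ for all $g$. Then there are a vector $\eta$ with
$\|\eta-\xi\|\le2\eps$ and finitely supported probability measures $\mu_n$ on $G$ such that,
for all $v\in G$,
\[ \|\pi(v)\eta-\eta\|^2\le\liminf_n\int\big(\beta(vg)+\beta(v^{-1}g)-2\beta(g)\big)\,d\mu_n(g). \]
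\end{lem}

\begin{proof}
Let $(\mu_n)$ be a minimizing sequence for $I(\mu)=\|\pi(\mu)\xi\|^2+\int\beta\,d\mu$, with
$I(\mu_n)\le I(\delta_\1)=1$. By the parallelogram law, $\eta_n=\pi(\mu_n)\xi$ converges to
some $\eta$. As $\int\beta\,d\mu_n\le1$, we have $\|\eta-\xi\|\le2\eps$. Put
$\nu=\frac12\delta_\1+\frac14\delta_v+\frac14\delta_{v^{-1}}$. Then $0\le\pi(\nu)\le\1$, so
\[ \|\pi(\nu)\eta_n\|^2\le\la\pi(\nu)\eta_n,\eta_n\ra=\|\eta_n\|^2-\tfrac14\|\pi(v)\eta_n-\eta_n\|^2. \]
The assertion follows from $\liminf_n\,(I(\nu*\mu_n)-I(\mu_n))\ge0$.
\end{proof}

\begin{cor}\label{vectors}
\begin{enumerate}[\rm(i)]
\item In a representation of $\tU(\cA)$ there is a dense set of vectors $\eta$, each having a
constant $L$ with $\|W(a)\eta-W(b)\eta\|^2\le L\|a-b\|$ for all $a,b\in\cA_\sa$.
\item In a normal representation of $\U(\cM)$ there is a dense set of vectors $\eta$, each
having a positive normal functional $\varphi$ with
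$\|\pi(u)\eta-\eta\|^2\le\varphi(|u-\1|^2)$ for all $u\in\U(\cM)$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Let $\ell(g)$ be the infimum of $\sum_j\|a_j\|$ over all factorizations
$g=\prod_j\exp(ia_j)$. It is symmetric, subadditive and conjugation invariant, and its
sublevel sets are arbitrarily small identity neighborhoods. Hence Lemma~\ref{smooth} applies
to a large multiple $\beta$ of $\ell$, and gives $\|\pi(v)\eta-\eta\|^2\le2\beta(v)$.
Moreover
\[ \ell(\exp(-ib)\exp(ia))\le m\,\ell(\exp(-ib/m)\exp(ia/m))\le\|a-b\|+O(1/m). \]

(ii) Each $u$ is $e^{ia}$ with $a^2\le3|u-\1|^2$. By normality, Lemma~\ref{smooth} therefore
applies to $\beta(u)=\omega(|u-\1|^2)=2\re\omega(\1-u)$ for a suitable positive normal
$\omega$. The integrand is $2\re\omega(|v-\1|^2u)$. Let $y$ be a $\sigma$-weak cluster point
of $\int u\,d\mu_n(u)$, and take for $\varphi$ the positive part of the hermitian functional
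given on $\cM_\sa$ by $x\mapsto2\re\omega(xy)$.
\end{proof}

\subsection{Positive definite functions on the additive group}

\begin{prop}\label{control}
Let $\cB$ be a $C^*$-algebra and $\phi$ a real positive definite function on $(\cB_\sa,+)$
with $\phi(0)=1$ and $1-\phi(x)\le\|x\|$. Then there is a positive functional $\omega$ on
$\cB$ with $(1-\phi(x))^4\le\omega(x^2)$ for all $x\in\cB_\sa$.
\end{prop}

\begin{proof}
By Bochner's theorem, on each finite dimensional subspace $\phi$ is the characteristic
function of a random real linear functional $X$, which we extend complex linearly. Write
$\|f\|_{1/2}=(\E|f|^{1/2})^2$. For self-adjoint $x$,
\[ \mathbb P(|X(x)|>R)\le R\int_0^{2/R}(1-\phi(tx))\,dt\le2\|x\|/R. \]
Hence $\|X(x)\|_{1/2}\le C_1\|x\|$ for all $x\in\cB$, with an absolute constant $C_1$. Also
$(1-\phi(x))^4\le16\|X(x)\|_{1/2}^2$ for self-adjoint $x$. We shall prove that
\begin{equation}\label{eq:GT}
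\sum_{k=1}^n\|X(b_k)\|_{1/2}^2\le C_2\Big\|\sum_{k=1}^nb_k^2\Big\|\qquad(b_k\in\cB_\sa)
\end{equation}
with $C_2$ absolute. The minimax theorem on the weak-$*$ compact set of positive functionals
of norm at most $16C_2$ then yields $\omega$. We may assume $\|\sum_kb_k^2\|\le1$.

{\bf Step 1:} Let $\beta_1,\dots,\beta_{mn}$ be the list $m^{-1/2}b_1,\dots,m^{-1/2}b_n$
repeated $m$ times. For $z\in\T^{mn}$ define $(P_0,Q_0)=(\1,0)$ and
\[ (P_j,Q_j)=(P_{j-1},Q_{j-1})\,T_j,\qquad
T_j=\begin{pmatrix}z_j&0\\0&1\end{pmatrix}\begin{pmatrix}\1&\beta_j\\-\beta_j&\1\end{pmatrix}. \]
Thus $Q_j=Q_{j-1}+z_jP_{j-1}\beta_j$. The polynomial $P_j$ has degree at most one in each of
$z_1,\dots,z_j$, and its coefficient at $z_1\cdots z_j$ is $\1$.

Put $\Pi_k=T_1\cdots T_k$ for $k\le n$. Since $T_kT_k^*=\1+\beta_k^2$, and $\Pi_{k-1}$ is
within $O(m^{-1/2})$ of a unitary matrix with scalar entries,
\[ \Pi_k\Pi_k^*=\Pi_{k-1}\Pi_{k-1}^*+\Pi_{k-1}\beta_k^2\Pi_{k-1}^*
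=\Pi_{k-1}\Pi_{k-1}^*+\beta_k^2+O(m^{-3/2}). \]
The implied constants depend only on $n$. Hence $\|\Pi_n\|^2\le1+m^{-1}+O(m^{-3/2})$, and the
same holds for each of the $m$ repetitions. We fix $m$ so large that $\|Q_{mn}(z)\|\le2$ for
all $z$.

{\bf Step 2:} There is $c>0$ with
\[ \Big(\int_\T|s+zt|^{1/2}\,dz\Big)^4\ge|s|^2+c|t|^2\qquad(s,t\in\C). \]
Indeed, for $s=1$ the left side exceeds $1$ when $t\ne0$, equals $1+|t|^2/4+O(|t|^4)$ near
$0$, and is asymptotic to $|t|^2$ at infinity. Let $z$ be uniformly distributed and
independent of $X$, and put $f_j=X(Q_j)$, $d_j=X(P_{j-1}\beta_j)$. Integrating first over
$z_j$, and then using the reverse Minkowski inequality in $L^{1/4}$, we obtain
\[ \|f_j\|_{1/2}^2\ge\|f_{j-1}\|_{1/2}^2+c\,\|d_j\|_{1/2}^2. \]
On the torus, $d_j/(z_1\cdots z_{j-1})$ is a polynomial in $\bar z$ with constant term
$X(\beta_j)$. Subharmonicity gives $\|d_j\|_{1/2}\ge\|X(\beta_j)\|_{1/2}$. Therefore
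\[ c\sum_{k=1}^n\|X(b_k)\|_{1/2}^2=c\sum_{j=1}^{mn}\|X(\beta_j)\|_{1/2}^2\le\|f_{mn}\|_{1/2}^2\le4C_1^2, \]
which is \eqref{eq:GT}.
\end{proof}

\subsection{Expanders and singular functionals}

Let $\Gamma=\Z^2\rtimes\mathrm{SL}_2(\Z)$, with generators $\gamma_1,\dots,\gamma_4$, act on
$\Omega_m=(\Z/m)^2$. Let $E$ denote the average over $\Omega_m$. By Margulis \cite{Ma73} there
is $c_0>0$, independent of $m$, such that
\begin{equation}\label{eq:gap}
\sum_jE\|\gamma_j\xi-\xi\|^2\ge c_0\,E\|\xi-E\xi\|^2
\end{equation}
for all Hilbert space valued functions $\xi$ on $\Omega_m$. In this subsection $\cA$ is unital.

\begin{lem}\label{coboundary}
If $h\in\ell^\infty(\Omega_m,\cA)$, $0\le h\le\1$ and $\eps>0$, then
$h\le Eh+2\eps+\sum_j(\gamma_jk_j-k_j)$ for some self-adjoint $k_j$ with
$\|k_j\|\le(c_0\eps)^{-1}$.
\end{lem}

\begin{proof}
A state $\omega$ of $\ell^\infty(\Omega_m,\cA)$ is represented by a function $\xi$ with
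$E\|\xi\|^2=1$ and values in the positive cone of the standard form of $\cA^{**}$. The vector
functional of the constant function $E\xi$ vanishes on $h-Eh$. By \eqref{eq:gap} and the
Powers--St\o rmer inequality,
\begin{align*}
\omega(h-Eh)&\le2\big(E\|\xi-E\xi\|^2\big)^{1/2}
\le2\Big(c_0^{-1}\sum_j\|\omega\circ\gamma_j-\omega\|\Big)^{1/2}\\
&\le\eps+(c_0\eps)^{-1}\sum_j\|\omega\circ\gamma_j-\omega\|.
\end{align*}
Thus $\inf_{k}\omega\big(h-Eh-\sum_j(\gamma_jk_j-k_j)\big)\le\eps$ for each $\omega$, where
the $k_j$ range over the stated ball. Now apply the minimax theorem.
\end{proof}

Fix a free ultrafilter $\cU$ on $\N$ and a sequence $(m_k)$. Let $\cC$ be the
$C^*$-ultraproduct of the algebras $\ell^\infty(\Omega_{m_k},\cA)$, on which $\Gamma$ and $E$
act, and put
\begin{equation}\label{eq:J}
\cJ=\{x\in\cC:E(x^*x)=E(xx^*)=0\},\qquad\cB=\ell^\infty(\N,\cJ).
\end{equation}
These are $\Gamma$-invariant hereditary $C^*$-subalgebras of $\cC$ and
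$\ell^\infty(\N,\cC)$, respectively.

\begin{lem}\label{three}
Let $\omega$ be a positive functional on $\cB$ and $\eps>0$. There are
$\omega_1,\omega_2,\omega_3$ in the $\Gamma$-orbit of $\omega$ and contractions
$p_1,p_2,p_3\in\cB^1$ with sum $\1$, such that $\omega_k(p_i^*p_i)\le4\eps$ whenever $i\ne k$.
\end{lem}

\begin{proof}
A $\Gamma$-invariant state of $\cB$ would extend uniquely, hence invariantly, to a state of
$\ell^\infty(\N,\cC)$. Lemma~\ref{coboundary}, applied in each coordinate, shows that this
extension vanishes on every positive $h$ with $Eh=0$, and therefore on $\cB$. So $\cB$ has no
invariant state.

For any positive functional $\nu$ on $\cB$, the vector of minimal norm in the closed convex
hull of the vectors $(\nu\circ\gamma)^{1/2}$, $\gamma\in\Gamma$, is invariant and lies in the
positive cone. It is therefore zero, whence
$\inf_\gamma\la\nu^{1/2},(\nu\circ\gamma)^{1/2}\ra=0$. By the Powers--St\o rmer inequality,
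$\sup_\gamma\|\nu-\nu\circ\gamma\|=2\|\nu\|$. Consequently there are $\gamma$ and
$0\le e\le\1$ in $\cB^1$ with $\nu(e)+(\nu\circ\gamma)(\1-e)\le\eps$.

Applying this to $\omega_1=\omega$, and then to $\omega_1+\omega_2$, we find translates
$\omega_2,\omega_3$ of $\omega$ and positive contractions $f,e$ with
\[ \omega_1(f)+\omega_2(\1-f)\le\eps,\qquad(\omega_1+\omega_2)(e)+\omega_3(\1-e)\le\eps. \]
Take $p_1=(\1-f)(\1-e)$, $p_2=f(\1-e)$ and $p_3=e$.
\end{proof}

\subsection{Strong continuity}

\begin{prop}\label{strong}
In every representation of $\tU(\cA)$, if a bounded net $a_\alpha\in\cA_\sa$ tends strongly to
$0$ in $\cA^{**}$, then $W(a_\alpha)\to\1$ strongly.
\end{prop}

\begin{proof}
We may assume that $\cA$ is unital, because $\tU(\cA^1)=\tU(\cA)\times\R$, and that
$\|a_\alpha\|\le1$. If the assertion fails, there are a vector $\eta$ as in
Corollary~\ref{vectors}(i), some $c>0$ and a subnet with $\|W(a_\alpha)\eta-\eta\|\ge c$. Since
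$a_\alpha^2\to0$ weakly, some rational convex combination of these squares has norm at most
$1/k$. Repeating entries, we obtain $m_k$ and a self-adjoint contraction
$b_k\in\ell^\infty(\Omega_{m_k},\cA)$ with
\[ \|E(b_k^2)\|\le1/k,\qquad E\|W(b_k)\eta-\eta\|^2\ge c^2. \]
Form $\cJ$ and $\cB$ as in \eqref{eq:J}.

{\bf Step 1:} For $x=(x_k)$ and $y=(y_k)$ in $\cJ_\sa$ and $s>0$, put
\[ d(x,y)^2=\lim_\cU E\|W(x_k)\eta-W(y_k)\eta\|^2,\qquad F(s)=\sup_{\|x\|\le s}d(x,0). \]
Then $d$ is a well-defined $\Gamma$-invariant pseudometric with $d(x,y)^2\le L\|x-y\|$, and
$d^2$ is a negative definite kernel. We have $F(s)^2\le Ls$, $F(ms)\le mF(s)$ for $m\in\N$,
and $F(1)\ge c$. So $F(s)^2/s$ is positive and bounded, and we can choose $s_n\in(0,1/n]$ at
which it is at least half its supremum over $(0,1/n]$. Thus
\begin{equation}\label{eq:peak}
F(ts_n)^2\le2t\,F(s_n)^2\qquad(0<t\le1).
\end{equation}
If $\|x\|,\|y\|\le s$ and $s$ is small, the Campbell--Hausdorff formula gives
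$\exp(-iy)\exp(ix)=\exp(i(x-y))\exp(iw)$ in each coordinate, with $w\in\cJ_\sa$ and
$\|w\|\le Cs^2$. Therefore
\begin{equation}\label{eq:abel}
|d(x,y)-d(x-y,0)|\le F(Cs^2).
\end{equation}

{\bf Step 2:} For $x=(x_n)\in\cB_\sa$ define
\[ \Psi(x)=\lim_\cU\frac{d(s_nx_n,0)}{F(s_n)}. \]
This is finite, $\Gamma$-invariant and not identically zero. By \eqref{eq:peak},
$\Psi(x)^2\le2\|x\|$ for $\|x\|\le1$, and $F(Rs_n^2)/F(s_n)\to0$ for each $R$. Hence
\eqref{eq:abel} gives
\[ \Psi(x-y)=\lim_\cU d(s_nx_n,s_ny_n)/F(s_n). \]
It follows that $\Psi$ is subadditive and that $\Psi^2$ is negative definite on the
\emph{additive} group $\cB_\sa$. By Schoenberg's theorem, $\phi=e^{-\Psi^2/2}$ satisfies the
hypotheses of Proposition~\ref{control}. Let $\omega$ be the resulting functional. By
invariance, every translate of $\omega$ satisfies the same inequality.

{\bf Step 3:} Let $b\in\cB_\sa$ be a contraction, and choose $\omega_k$, $p_i$ as in
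Lemma~\ref{three}. Then $b$ is the sum of the six self-adjoint elements
\[ b_{ii}=p_i^*bp_i,\qquad b_{ij}=p_i^*bp_j+p_j^*bp_i\quad(i<j). \]
For $k\notin\{i,j\}$ we have $\omega_k(b_{ij}^2)\le16\eps$, so
$(1-\phi(b_{ij}))^4\le16\eps$. Letting $\eps\to0$ and using subadditivity, we get
$\Psi(b)=0$. Hence $\Psi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension}]
For self-adjoint $a,b$ of norm at most $1/4$ we have $W(a)W(b)=W(a*b)$, where
$a*b=-i\log(e^{ia}e^{ib})$. The operation $*$ is a uniform limit of polynomials, hence
strongly continuous on this ball of $\cA^{**}$. Let $a_\alpha\in\cA_\sa$ be a net in the ball
converging strongly to $a\in\cA^{**}$. Then
$W(a_\beta)^*W(a_\alpha)=W((-a_\beta)*a_\alpha)\to\1$ by Proposition~\ref{strong}, and likewise
for $-a_\alpha$. So $W(a_\alpha)$ converges strongly to a unitary that depends only on $a$. By
Kaplansky's theorem this extends $W$ to a strongly continuous map on the ball of $\cA^{**}$,
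still satisfying $W(a)W(b)=W(a*b)$. This local homomorphism extends to the simply connected
group $\tU(\cA^{**})$. The extension is normal because $W(a)=W(a/m)^m$. The other assertions
follow by density.
\end{proof}

\section{Normal representations for von Neumann algebras}\label{sec:4}

In this section $\cM$ is any von Neumann algebra. We first prove the following theorem, and
then analyze the bounded representations that occur in it.

\begin{thm}\label{normal}
Every normal representation $\pi$ of $\tU(\cM)$ is a product $\chi\pi_0$, where $\chi$ is a
normal representation with values in the center of $\pi(\tU(\cM))''$, and $\pi_0$ is a normal
representation of $\U(\cM)$ which is a direct sum of bounded ones. If $\cM$ is properly
infinite, one can take $\chi=\1$.
\end{thm}

Given a representation on $\cH$ and $t>0$, let $\cH_t$ be the largest invariant subspace on
which $\|W(a)-\1\|\le t\|a\|$ for all $a\in\cM_\sa$. By the spectral theorem,
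\begin{equation}\label{eq:Ht}
\cH_t=\{\xi:\|(W(a)-\1)^k\xi\|\le(t\|a\|)^k\|\xi\|\ \text{ for all }a\in\cM_\sa,\ k\in\N\},
\end{equation}
and $\|\xi\|$ may be replaced here by any constant. The projection onto $\cH_t$ is central,
and the representation is a direct sum of bounded ones if and only if $\bigcup_t\cH_t$ is
dense. Hence it suffices to prove the theorem separately for finite type~I algebras and for
divisible algebras.

The next fact is known (cf.\ \cite{ASS71,Ha78}). We include a proof covering all types at once.

\begin{lem}\label{loops}
The kernel of $\tU(\cM)\to\U(\cM)$ is generated by the elements $\exp(2\pi ie)$, where $e$ is
a projection.
\end{lem}

\begin{proof}
The quotient of $\tU(\cM)$ by these central elements is a connected covering of $\U(\cM)$, so
we need only find a continuous section. Send $u=e^{ia}$ to the class of $\exp(ia)$. This is
well defined, since $a$ commutes with a fixed Borel logarithm of $u$ and differs from it by an
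element with finite spectrum in $2\pi\Z$. The section is continuous along every path that has
a continuous self-adjoint logarithm. It suffices to join $u$ to every sufficiently close $u'$
by three such paths inside a prescribed neighborhood of $u$.

Let $I_\pm$ be small open arcs centered at $\pm1$. Let $\tilde u$ be the function of $u$
obtained by moving the spectrum in $I_\pm$ to $\pm1$. The first path joins $u$ to $\tilde u$
inside $\{u\}''$. Let $e'$ be the spectral projection of $u'$ for the upper half circle.
Choose continuous functions $k_\pm$, supported in $I_\pm$ and equal to $1$ near $\pm1$. Then
$e'=e'k_+(u')+e'k_-(u')+h(u')$ for a fixed continuous function $h$. Since
$\tilde uk_\pm(u)=\pm k_\pm(u)$, we see that $\|[e',\tilde u]\|\to0$ as $u'\to u$. So there
are unitaries $\hat u\to\tilde u$ that commute with $e'$. A short path from $\tilde u$ to
$\hat u$ has a continuous logarithm, because $\tilde u$ has a spectral gap. So does a short
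path from $\hat u$ to $u'$ commuting with $e'$, because each of its two blocks has spectrum
close to a half circle.
\end{proof}

\subsection{Finite algebras of type I}

\begin{prop}\label{finiteI}
Theorem~\ref{normal} holds if $\cM$ is finite of type~I. If $\pi$ is a factor representation,
$\pi_0$ can be taken to be a multiple of a tensor product of irreducible polynomial
representations of finitely many simple summands $M_{n_j}(\C)$, whose partitions have fewer
than $n_j$ rows.
\end{prop}

\begin{proof}
Write $\cM=\prod_nM_n(\C)\otimes Z_n$, with $Z_n$ abelian and with units $z_n$. A central
projection $z\le z_n$ gives a representation $\pi_z$ of $\SU(n)$. Let $m(z)$ be the operator
equal to $|\lambda|=\sum_i\lambda_i$ on its isotypic component of highest weight
$\lambda_1\ge\dots\ge\lambda_n=0$. For a finite set $\cP$ of orthogonal projections of this
kind, put
\[ \cF_\cP=\bigoplus_{z\in\cP}M_n(\C)z,\qquad m_\cP=\sum_{z\in\cP}m(z), \]
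where $n$ depends on $z$. The algebras $\cF_\cP$ form a directed family with strongly dense
union. If $\cF_\cP\subseteq\cF_{\cP'}$, then $m_{\cP'}$ commutes with $W(a)$ for
$a\in\cF_\cP$. Also $m_\cP\le m_{\cP'}$, since the constituents of $\lambda'\otimes\lambda''$
have at most $|\lambda'|+|\lambda''|$ boxes. So the spectral subspaces $\{m_\cP\le t\}$
decrease to a subspace $\cK_t$, whose projection is central by normality.

{\bf Step 1:} \emph{The union of the $\cK_t$ is dense.} Suppose a unit vector $\xi$ is
orthogonal to it. Choose $\delta$ and $N$ such that $\|W(a)\xi-\xi\|\le1/2$ whenever
$\|a\|\le2\pi$ and $\|az_n\|\le\delta$ for $n\le N$. For $n\le N$, let $\nu_n$ be the
normalized restriction of Haar measure on $\SU(n)$ to $\{e^{ia}:\tr a=0,\ \|a\|\le\delta\}$.
For $n>N$, let $\nu_n$ be Haar measure. Each element of $\SU(n)$ is $e^{ia}$ with $\tr a=0$
and $\|a\|\le2\pi$. Hence $T_\cP=\prod_{z\in\cP}\pi_z(\nu_n)$ satisfies $\|T_\cP\xi\|\ge1/2$.

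On the other hand, $\nu_n$ acts on the type $\lambda\ne0$ by a scalar of modulus less than
$1$. This scalar tends to $0$ as $\lambda\to\infty$, and it vanishes for $n>N$. So there is
$t$, independent of $\cP$, such that $T_\cP$ has norm at most $1/4$ on $\{m_\cP>t\}$. Then
$\limsup_\cP\|T_\cP\xi\|\le1/4$, a contradiction.

{\bf Step 2:} We work on $\cK_t$. For any central projection $z$, let $\kappa(z)$ be the
increasing limit of $m_\cP$ over those $\cP$ whose members lie under $z$. It is central, has
integer spectrum, and is additive in $z$. So $\kappa$ extends to a positive linear map on the
center of $\cM$, with $\kappa(\1)\le t$. If $z\to0$ strongly, then each fixed vector is almost
invariant under $\prod_{z'\in\cP}\SU(n)$, uniformly in $\cP$ under $z$. It is then close to
the kernel of $m_\cP$, and so $\kappa(z)\to0$. Thus $\kappa$ is normal. By
Example~\ref{ex:det},
\[ \chi(\exp ia)=W(\tau(a))\,e^{-i\kappa(\tau(a))} \]
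defines a central normal representation, consistently for all $t$. For $\pi_0=\chi^{-1}\pi$ we
have $W_0(a)=W(a-\tau(a))e^{i\kappa(\tau(a))}$. The type $\lambda$ occurs in
$(\C^n)^{\otimes|\lambda|}$, so $\|W_0(a)-\1\|\le3t\|a\|$ on $\cK_t$. This holds first for
$a\in\cF_\cP$, and then for all $a$ by normality.

For $z\le z_n$, the scalar $e^{2\pi i/n}\in\SU(n)$ acts in $\pi_z$ as $e^{2\pi im(z)/n}$. This
operator is multiplicative when $z$ is split, so it equals $e^{2\pi i\kappa(z)/n}$. Hence
$W_0(2\pi e)=\1$ for a minimal projection $e$ of $M_n(\C)z$. Every projection under
$z_1+\dots+z_N$ is conjugate to a finite sum of such projections. By normality and
Lemma~\ref{loops}, $\pi_0$ factors through $\U(\cM)$.

If $\pi$ is a factor representation, $\kappa$ is a normal scalar measure with integer values.
It is therefore concentrated on finitely many minimal central projections $z$, and for these
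$\rho_0(z)=\kappa(z)=m(z)$. This gives the last assertion.
\end{proof}

\subsection{Divisible algebras}

Suppose for the moment that $\cM$ is properly infinite. It then contains projections
$g_k\to0$ with $g_k\sim\1\sim\1-g_k$. By comparison, for each projection $e$ there is a
central decomposition with $e\sim\1$ on one summand and $\1-e\sim\1$ on the other. So $e$ is a
sum of two projections with complements equivalent to $\1$, and these can be conjugated under
$g_k$. Thus:
\begin{equation}\label{eq:small}
\begin{minipage}{0.8\textwidth}
each projection of a properly infinite algebra is a sum of two projections having unitary
conjugates that tend strongly to $0$.
\end{minipage}
\end{equation}

\begin{prop}\label{divisible}
Theorem~\ref{normal} holds if $\cM$ is divisible.
\end{prop}

\begin{proof}
{\bf Step 1:} \emph{The central factor.} The central unitary $W(2\pi e)$ is multiplicative on
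orthogonal sums and depends only on the conjugacy class of the projection $e$. On the properly
infinite part it equals $\1$, by \eqref{eq:small} and normality. On the type II$_1$ part, the
projections with $\tau(e)=z$ form one conjugacy class for each central $0\le z\le\1$. So
$c(\tau(e))=W(2\pi e)$ defines a map with $c(z+z')=c(z)c(z')$ for $z+z'\le\1$. It extends to a
representation of the additive group of self-adjoint central elements. This representation is
strongly continuous on bounded sets, since $\tau(e_\alpha)\to0$ implies $e_\alpha\to0$. Put
$\chi(\exp ia)=c(\tau(a)/2\pi)$. By Lemma~\ref{loops}, $\chi^{-1}\pi$ factors through
$\U(\cM)$. From now on we assume that $\pi$ itself does.

{\bf Step 2:} \emph{Differentiable vectors.} Let $\cD$ be the space of all $\zeta$ with
$\|W(a)\zeta-\zeta\|\le C_\zeta\|a\|$ for $a\in\cM_\sa$. It is dense by
Corollary~\ref{vectors}(ii), it contains the closed convex hull of the orbit of each of its
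vectors, and it lies in the domain of every $\rho(a)$. For $\zeta\in\cD$,
$W(ta)W(tb)\zeta-W(t(a+b))\zeta=O(t^2)$. So $a\mapsto\rho(a)\zeta$ is linear and bounded, and
we extend it complex linearly. Then $\rho(x^*)$ is formally adjoint to $\rho(x)$, and
$\pi(u)\rho(x)\zeta=\rho(uxu^*)\pi(u)\zeta$. In particular $t\mapsto\rho(b)W(ta)\zeta$ is
continuous. We may therefore differentiate
$\la\rho(e^{ita}be^{-ita})\zeta,\zeta\ra=\la\rho(b)W(-ta)\zeta,W(-ta)\zeta\ra$ at $t=0$, which
gives
\begin{equation}\label{eq:comm}
\la\rho([x,x^*])\zeta,\zeta\ra=\|\rho(x^*)\zeta\|^2-\|\rho(x)\zeta\|^2\qquad(x\in\cM).
\end{equation}

{\bf Step 3:} \emph{A number operator for a corner.} Let $e_1,\dots,e_{n-1},g$ be equivalent
orthogonal projections with sum $\1$. Put $f=\1-g$, and choose $v_i$ with $v_i^*v_i=g$,
$v_iv_i^*=e_i$. Let $\cK$ be the space of vectors fixed by $\U(g\cM g)$, with projection $P_g$.
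As $P_g\zeta$ lies in the closed convex hull of the orbit of $\zeta$, the space $\cK\cap\cD$ is
dense in $\cK$. On it we consider the closable quadratic form
\[ \fq(\zeta)=\sum_{i<n}\big(\|\rho(v_i)\zeta\|^2+\|\rho(v_i^*)\zeta\|^2\big). \]
Fix $\zeta\in\cK\cap\cD$. The sesquilinear form $B(b,b')=\la\rho(b)\zeta,\rho(b')\zeta\ra$ on
$f\cM g$ is invariant under right multiplication by $\U(g\cM g)$. By linearity,
$B(bx,b')=B(b,b'x^*)$ for all $x\in g\cM g$. Put $\vartheta(a)=\sum_iB(av_i,v_i)$. For
$y\in f\cM f$, expanding $yv_i=\sum_jv_j(v_j^*yv_i)$ gives
\[ \sum_i\|\rho(yv_i)\zeta\|^2=\sum_{i,j}B(yv_iv_i^*y^*v_j,v_j)=\vartheta(yy^*). \]
Likewise $\sum_i\|\rho((yv_i)^*)\zeta\|^2=\vartheta'(yy^*)$ for a linear functional
$\vartheta'$. Both functionals are positive on $f\cM f$, and
$\fq(\zeta)=\vartheta(f)+\vartheta'(f)$.

Taking $y$ unitary shows that $\fq$ is invariant under $\U(f\cM f)$. Summing \eqref{eq:comm}
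over $x=yv_i$, and using $\rho(g\cM g)\zeta=0$, shows that
$\la\rho(a)\zeta,\zeta\ra=\vartheta'(a)-\vartheta(a)$ for $a\in f\cM f$. For self-adjoint
$a\in f\cM f$ we thus have $|\la\rho(a)\zeta,\zeta\ra|\le\|a\|\,\fq(\zeta)$. Polarizing, and
integrating along $s\mapsto W(sa)$, we obtain
\[ |\la W(a)\zeta-\zeta,\zeta'\ra|\le\|a\|\,\fq(\zeta)^{1/2}\fq(\zeta')^{1/2}. \]
This inequality extends to the closure of $\fq$. The associated positive operator $N_g$ on
$\cK$ commutes with $\U(f\cM f)$. Hence its spectral subspace $\{N_g\le t\}$ is invariant
under this group, and
\begin{equation}\label{eq:corner}
\|W(a)-\1\|\le t\|a\|\quad\text{on }\{N_g\le t\},\qquad a\in(f\cM f)_\sa.
\end{equation}

{\bf Step 4:} \emph{Letting the corner grow.} Let $\eta$ and $\varphi\ne0$ be as in
Corollary~\ref{vectors}(ii). Given $n$ and a normal state $\varphi'$, we can choose $g$ among
$n$ equivalent projections with sum $\1$ so that
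$(\varphi+\varphi(\1)\varphi')(g)\le2\varphi(\1)/n$. So there is a net of data as in Step~3
with $g_\alpha\to0$ strongly and $n_\alpha\varphi(g_\alpha)\le2\varphi(\1)$.

For $a=v_i+v_i^*$ and $a=\sqrt{-1}\,(v_i-v_i^*)$, the element $a^2=e_i+g$ commutes with
$\U(g\cM g)$. So the bound $\|W(sa)\zeta-\zeta\|^2\le s^2\varphi(e_i+g)$ holds on the orbit of
$\eta$ under this group, and hence for $\zeta=P_g\eta$. It follows that
\[ \fq(P_g\eta)\le\sum_{i<n}\varphi(e_i+g)\le3\varphi(\1),\qquad\|P_g\eta-\eta\|^2\le4\varphi(g). \]
Let $\zeta_\alpha$ be the projection of $\eta$ onto $\{N_{g_\alpha}\le t\}$, and let $\zeta$
be a weak cluster point of this net. Then $\|\zeta-\eta\|^2\le3\varphi(\1)/t$. For
$a\in\cM_\sa$, the elements $a_\alpha=f_\alpha af_\alpha$ converge strongly to $a$. By
\eqref{eq:corner}, $\|(W(a_\alpha)-\1)^k\zeta_\alpha\|\le(t\|a\|)^k\|\eta\|$. By normality,
$W(a_\alpha)\to W(a)$ strongly together with the adjoints, so the same bound holds for
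$(W(a)-\1)^k\zeta$. By \eqref{eq:Ht}, $\zeta\in\cH_t$. Hence $\bigcup_t\cH_t$ is dense.
\end{proof}

This completes the proof of Theorem~\ref{normal}.

\subsection{Highest weight vectors}

We use the following case of the factorization theorem of \cite{BN15}, recalled in
\cite[\S1]{BN16}. If $\cN$ is a unital $C^*$-algebra and $P\colon\cN\to B(\cK)$ is a continuous
holomorphic polynomial, homogeneous of degree $p$, which is unital, multiplicative and
$*$-preserving, then $P(x)=\Phi(x^{\otimes p})$ for a representation $\Phi$ of $S^p(\cN)$.

In a bounded representation of $\U(\cM)$, the operator $\rho(e)$ has integer spectrum for each
projection $e$. So there is a largest number $d$ that is an eigenvalue of some $\rho(2e-\1)$.
We call $d$ the \emph{degree}.

\begin{prop}\label{highest}
Let $\pi$ be a nonzero bounded normal representation of $\U(\cM)$ of degree $d$.
\begin{enumerate}[\rm(i)]
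\item There are $p,q$ with $p+q=d$, commuting normal representations $\sigma_k$ as in
Example~\ref{ex:tensor} and a projection $e$, such that some nonzero vector in the range of
$\prod_{k\le p}\sigma_k(e)\prod_{k>p}\sigma_k(\overline{\1-e})$ generates, under
$u\mapsto\prod_{k\le p}\sigma_k(u)\prod_{k>p}\sigma_k(\bar u)$, a copy of a subrepresentation
of $\pi$.
\item If $\cM$ is divisible, then $d$ is an eigenvalue of $\rho(2e-\1)$ for every projection
with $e\sim\1-e$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Choose $s=e-f$, with $f=\1-e$, such that $\cK=\ker(\rho(s)-d)\ne0$. The space $\cK$ is
invariant under $\rho(e\cM e+f\cM f)$. It is annihilated by $\rho(e\cM f)$, which raises the
eigenvalue by $2$. For projections $e'\le e$ and $f'\le f$, the maximality of $d$, applied to
the symmetries $s-2e'$ and $s+2f'$, gives
\begin{equation}\label{eq:sign}
\rho(e')\ge0\quad\text{and}\quad\rho(f')\le0\quad\text{on }\cK.
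\end{equation}
Let $\cK_0\subseteq\cK$ be a nonzero joint eigenspace on which $\rho(e)=p$ and $\rho(f)=-q$.

For $x$ near the unit of $e\cM e$, put $P(x)=\exp\rho(\log x)|_{\cK_0}$. This map is
holomorphic and locally multiplicative. If $y=\sum_jy_je_j$ is self-adjoint with finite
spectrum, then $P(e+zy)=\prod_j(1+zy_j)^{\rho(e_j)}$ is a polynomial in $z$ of degree at most
$p$, by \eqref{eq:sign}. So the Taylor terms of $P$ of degree greater than $p$ vanish on
self-adjoint elements, and hence identically. Thus $P$ extends to a polynomial on $e\cM e$,
which is multiplicative, $*$-preserving and homogeneous of degree $p$ by the identity theorem.
Therefore $P(x)=\Phi_+(x^{\otimes p})$. In the same way,
$\exp(-\rho(\log y^*))|_{\cK_0}=\Phi_-(\bar y^{\otimes q})$ for $y$ near the unit of $f\cM f$.
The representations $\Phi_+$ and $\Phi_-$ commute.

A unitary $u$ near $\1$ has a Gauss decomposition
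\[ u=e^{b'}\big(eue+(fu^*f)^{-1}\big)e^{b},\qquad b\in e\cM f,\quad b'\in f\cM e, \]
where the inverse is taken in $f\cM f$. For a unit vector $\zeta\in\cK_0$ we have
$\rho(b)\zeta=\rho(b')^*\zeta=0$. The local holomorphic extension of $\pi$ then gives
\[ \la\pi(u)\zeta,\zeta\ra
=\big\la\Phi_+\big((eue)^{\otimes p}\big)\Phi_-\big(\overline{fuf}^{\,\otimes q}\big)\zeta,\zeta\big\ra. \]
Both sides are analytic, so this holds for all $u\in\U(\cM)$.

Compression and symmetrization are completely positive. So the right side equals
$\omega(u^{\otimes p}\otimes\bar u^{\otimes q})$ for a state $\omega$ of
$\cM^{\otimes p}\otimes\overline\cM{}^{\otimes q}$ with
$\omega(e^{\otimes p}\otimes\bar f^{\otimes q})=1$. Let the $\sigma_k$ define its GNS
representation. The restriction of $\omega$ to each of the first $p$ factors is the normal
state $p^{-1}\la\rho(e\cdot e)\zeta,\zeta\ra$, and similarly for the others. The normal part of
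$\sigma_k$ therefore contains the cyclic vector and is invariant under all $\sigma_l$, so
$\sigma_k$ is normal. The assertion follows from the uniqueness of cyclic representations.

(ii) We may assume $d\ge1$. Split $\cM$ into its type II$_1$ part and two properly infinite
parts, on which $e\sim\1$ and $f\sim\1$, respectively. On the first, divide $e$ and $f$ into
$2d$ equivalent pieces each, and put $g_i=e_i+f_i$. On the other two, let $g_1,\dots,g_{2d}$
divide $e$, respectively $f$, into pieces equivalent to $\1$. By \eqref{eq:sign}, the commuting
operators $\rho(g_is)$ have nonnegative integer spectrum on $\cK$, and their sum is at most
$d$ there. So some nonzero $\zeta\in\cK$ is annihilated by $d$ of them, say for $i\in I$. The
symmetry $s'=s-2\sum_{i\in I}g_is$ satisfies $\rho(s')\zeta=d\zeta$, and its two spectral
projections are equivalent. All such symmetries are unitarily conjugate.
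\end{proof}

\section{Representations of unitary groups of $C^*$-algebras}\label{sec:5}

We return to an arbitrary $C^*$-algebra $\cA$, with $\cM=\cA^{**}$ and $\bz$ as in
Section~\ref{sec:2}.

\begin{thm}\label{structure}
Let $G$ be a group with $\U(\cA)_0\subseteq G\subseteq\U(\cA)$, and let $\pi$ be a
representation of $G$. There are a representation $\psi$ of $G$ and a normal representation
$\pi_0$ of $\U(\cM)$, with commuting ranges in $\pi(G)''$, such that:
\begin{enumerate}[\rm(i)]
\item $\pi(u)=\psi(u)\pi_0(u)$ for $u\in G$;
\item $\psi(\U(\cA)_0)$ lies in the center of $\pi(G)''$;
\item $\pi_0$ is a direct sum of subrepresentations of tensor representations.
\end{enumerate}
If $\pi$ is a factor representation, in particular if it is irreducible, then $\pi$ is bounded.
\end{thm}

\begin{proof}
Pull $\pi$ back to $\tU(\cA)$, extend it by Theorem~\ref{extension}, and factor the extension
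as $\chi\pi_0$ by Theorem~\ref{normal}. Then $\pi_0$ takes values in
$\cR_0=\pi(\U(\cA)_0)''$. Assertion (iii) follows from Proposition~\ref{highest}(i) and Zorn's
lemma.

For $u\in G$, both $\pi(u)$ and $\pi_0(u)$ conjugate $W(a)$ to $W(uau^*)$ for $a\in\cA_\sa$.
So $\psi(u)=\pi_0(u)^*\pi(u)$ lies in $\cR_0'$. It follows that $\psi$ is a representation
commuting with $\pi_0$. For $u\in\U(\cA)_0$, we have $\psi(u)\in\cR_0\cap\cR_0'$. This operator
commutes with the ranges of both $\psi$ and $\pi_0$, which proves (ii).

If $\pi(G)''$ is a factor, then $\psi$ is scalar on $\U(\cA)_0$. The projections onto the
subspaces $\cH_t$ of $\pi_0$ are central in $\pi(G)''$, so one of them equals $\1$.
\end{proof}

\subsection{The unitary dual}

\begin{prop}\label{functor}
Let $\Phi$ and $\Phi'$ be regular representations of $S^{p,q}(\cA)$ and $S^{p',q'}(\cA)$. If
$(p,q)\ne(p',q')$, then $\pi_\Phi^\circ$ and $\pi_{\Phi'}^\circ$ are disjoint representations
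of $\U(\cA)_0$. If $(p,q)=(p',q')$, restriction is a bijection from the intertwiners of
$\Phi,\Phi'$ onto those of $\pi_\Phi^\circ,\pi_{\Phi'}^\circ$. In particular, the
subrepresentations of $\pi_\Phi^\circ$ are the top parts belonging to the subrepresentations
of $\Phi$.
\end{prop}

\begin{proof}
By density we may replace $\U(\cA)_0$ by $\U(\cM)$, or by $\U(\bz\cM)$. Put
$\cN=\Phi(S^{p,q}(\cA))''$ and $\cR=\pi_\Phi(\U(\cM))''\subseteq\cN$. The projections
$\Phi(e,\1-e)$ belong to $\cR$. So every nonzero subrepresentation of $\pi_\Phi^\circ$ has
degree $p+q$. It also has $\rho(\1)=p-q$, which proves the first assertion.

For the second, by passing to $\Phi\oplus\Phi'$, it suffices to show that restriction is an
isomorphism $\cN'\to\cR'|_{\cH_\Phi^\circ}$. Choose $n>p+q$ and equivalent orthogonal
projections $e_1,\dots,e_{2n}$ with sum $\bz$. Put
\[ e=e_1+\dots+e_n,\qquad f=\bz-e,\qquad P=\Phi(e,f)\in\cR. \]

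The central support of $P$ in $\cN$ is $\1$. Indeed, write $e_I=\sum_{i\in I}e_i$. Expanding
$\Phi(\bz,\bz)$ in terms of the $\sigma_k(e_i)$ shows that the projections $\Phi(e_I,e_J)$ with
$|I|=|J|=n$ have supremum $\1$. Each of them is conjugate to $P$ by a unitary $\Phi(u,w)$.

The central support of $P$ in $\cR$ is the projection onto $\cH_\Phi^\circ$. Indeed, by
Proposition~\ref{highest}(ii), $P$ does not vanish on any nonzero subrepresentation of
$\pi_\Phi^\circ$.

Finally, $P\cR P=P\cN P$. For unitaries $x\in e\cM e$ and $y\in f\cM f$ we have
$\Phi(x,y)=P\pi_\Phi(x+y)P\in P\cR P$. As $\Phi(x,y)$ is a holomorphic polynomial in
$(x,\bar y)$, it lies in $P\cR P$ for all $x\in e\cM e$, $y\in f\cM f$. These operators span a
weakly dense subspace of $P\cN P$. Thus restriction to the range of $P$ maps both $\cN'$ and
$\cR'|_{\cH_\Phi^\circ}$ isomorphically onto the commutant of $P\cN P$.
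\end{proof}

We write $\widehat{S^{p,q}(\cA)}_{\rm reg}$ for the set of classes of regular irreducible
representations.

\begin{thm}\label{dual}
For every $C^*$-algebra $\cA$, the map
\[ \Hom(\U(\cA)_0,\T)\times\Lambda(\cA)\times\bigsqcup_{p,q\ge0}\widehat{S^{p,q}(\cA)}_{\rm reg}
\longrightarrow\widehat{\U(\cA)_0},\qquad
(\psi,[\sigma],[\Phi])\mapsto[\psi\otimes\sigma\otimes\pi_\Phi^\circ], \]
is a bijection onto the set of classes of all irreducible representations.
\end{thm}

\begin{proof}
The representation $\sigma\otimes\pi_\Phi^\circ$ extends normally to an outer tensor product of
irreducible representations of $\U((\1-\bz)\cM)$ and $\U(\bz\cM)$. So it is irreducible.

Let $\pi$ be irreducible, and write $\pi=\psi\pi_0$ as in Theorem~\ref{structure}. Then $\psi$
is scalar and $\pi_0$ is irreducible. The simple summands of $(\1-\bz)\cM$ correspond to the
finite dimensional irreducible representations of $\cA$. By Proposition~\ref{finiteI},
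$\U((\1-\bz)\cM)$ thus acts by a multiple of some $[\sigma]\in\Lambda(\cA)$. So
$\pi_0\cong\sigma\otimes\pi'$, where $\pi'$ is an irreducible bounded normal representation of
$\U(\bz\cM)$. By Proposition~\ref{highest}(i), $\pi'$ is contained in the top part for a regular
representation. By Proposition~\ref{functor}, $\pi'\cong\pi_\Phi^\circ$ with $\Phi$ regular
and irreducible.

Now suppose $\psi\otimes\sigma\otimes\pi_\Phi^\circ\cong\psi'\otimes\sigma'\otimes\pi_{\Phi'}^\circ$.
The normal extensions to $\tU(\cM)$ are then equivalent. Those of $\psi,\psi'$ are given by
normal hermitian traces $\theta,\theta'$. Restriction to the groups $\SU(n)$ of the simple
summands of $(\1-\bz)\cM$ shows that $\sigma\cong\sigma'$. Evaluation at $\exp(2\pi ie)$ shows
that $\theta-\theta'$ takes integer values on projections. Traces vanish on the properly
infinite part, and each projection in the type II$_1$ part splits into any number of
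equivalent pieces. Hence $\theta=\theta'$ on $\bz\cM$. Restricting to this summand, we get
$\pi_\Phi^\circ\cong\pi_{\Phi'}^\circ$, so $\Phi\cong\Phi'$ by Proposition~\ref{functor}.
Finally, if $\rho$ belongs to $\sigma\otimes\pi_\Phi^\circ$, the bounded operators
$\rho(a)+\theta(a)$ and $\rho(a)+\theta'(a)$ have the same spectrum. So $\theta=\theta'$.
\end{proof}

\subsection{Algebras of type I and algebras without traces}

\begin{cor}\label{typeI}
A $C^*$-algebra $\cA$ is of type~I if and only if every irreducible representation of
$\U(\cA)_0$ is the product of a one-dimensional representation and a finite tensor product
\eqref{eq:SW} of Schur--Weyl representations.
\end{cor}

\begin{proof}
An irreducible representation of $S^{p,q}(\cA)$ is contained in the restriction of an
irreducible representation of $\cA^{\otimes p}\otimes\overline\cA{}^{\otimes q}$. If $\cA$ is
of type~I, the latter is a Hilbert tensor product of irreducible representations. By
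Theorem~\ref{dual}, each irreducible representation of $\U(\cA)_0$ is then contained, up to a
scalar factor, in some
$\bigotimes_j\sigma_j^{\otimes p_j}\otimes\bar\sigma_j^{\otimes q_j}$ with pairwise
inequivalent irreducible $\sigma_j$. This is a finite sum of representations \eqref{eq:SW}.

If $\cA$ is not of type~I, then $\cM$ has a summand $\cN$ that is a factor of type II or III.
Let $\sigma$ be the representation of $\cA$ on the standard form of $\cN$, with modular
conjugation $J$. Then $\Phi(a\otimes\bar b)=\sigma(a)J\sigma(b)J$ is a regular irreducible
representation of $S^{1,1}(\cA)$. In $\pi_\Phi^\circ$, for $e\sim\1-e$ in $\cN$, the operator
$\rho(2e-\1)$ has both eigenvalues $\pm2$. In each representation of the stated form, $\rho$
is scalar on $\cN$.
\end{proof}

\begin{cor}\label{host}
If $\cA$ has no tracial state, then $(\Phi_{p,q})\mapsto\bigoplus_{p,q}\pi_{\Phi_{p,q}}$ is an
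equivalence between the category of representations of the $c_0$-sum
$\bigoplus_{p,q\ge0}S^{p,q}(\cA)$ and the category of representations of $\U(\cA)_0$.
\end{cor}

\begin{proof}
Here $\cM$ is properly infinite. In view of Theorems~\ref{extension} and \ref{normal} and
Propositions~\ref{highest} and \ref{functor}, it remains to show that
$\pi_\Phi^\circ=\pi_\Phi$. Each isometry $v\in\cM$ is a strong limit of unitaries. Indeed, if
$g_k\sim\1$ and $g_k\to0$, then $v(\1-g_k)$ extends to a unitary, because
$\1-v(\1-g_k)v^*\ge vg_kv^*\sim\1$. Choose isometries $s_1,s_2$ with complementary range
projections $e,f$. If $\xi\perp\cH_\Phi^\circ$, then $\Phi(eu,fu)\xi=0$ for all unitaries $u$,
hence for all isometries. Taking the isometry $(s_1+s_2)/\sqrt2$ gives $\Phi(s_1,s_2)\xi=0$.
As $\Phi(s_1,s_2)$ is an isometry, $\xi=0$.
\end{proof}

\section{Finite factor representations}\label{sec:6}

A \emph{character} of a topological group is a continuous, positive definite, conjugation
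invariant function with value $1$ at the identity. The \emph{indecomposable} characters are
the extreme ones, that is, the traces of finite factor representations. We use two results of
Enomoto and Izumi. First, for a II$_1$ factor with trace $\tr$, the characters
$\tr^p\,\overline{\tr}{}^{\,q}$ of its unitary group are indecomposable \cite[Thm.~1.5]{EI16}.
Second, the normalized character of $\U(n)$ with highest weight
$(\lambda_1,\lambda_2,\dots,0,\dots,-\mu_2,-\mu_1)$ differs from
$\tr^{|\lambda|}\,\overline{\tr}{}^{\,|\mu|}$ by at most $C_{\lambda,\mu}/n$, where $\tr$ is
the normalized trace \cite[\S3.2]{EI16}.

\begin{thm}\label{char}
Let $\cA$ be a unital $C^*$-algebra without finite dimensional representations, let
$\U(\cA)_0\subseteq G\subseteq\U(\cA)$ be a group, and put $Q=G/\overline{[G,\U(\cA)_0]}$. The
indecomposable characters of $G$ are exactly the functions
\begin{equation}\label{eq:char}
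u\mapsto\phi_Q(u)\prod_{i=1}^p\tau_i(u)\prod_{j=1}^q\overline{\tau_j'(u)},
\end{equation}
where $p,q\ge0$, the $\tau_i,\tau_j'$ are extremal tracial states of $\cA$, and $\phi_Q$ is an
indecomposable character of $Q$.
\end{thm}

\begin{proof}
Let $\pi=\psi\pi_0$ be a finite factor representation with trace $\tr$. The commuting algebras
$\psi(G)''$ and $\pi_0(G)''$ generate a factor. So both are factors, and
$\tr\pi(u)=\tr\psi(u)\tr\pi_0(u)$. By Theorem~\ref{structure}(ii), $\psi$ factors through $Q$.
It remains to find the indecomposable character $\phi_0=\tr\circ\,\pi_0$, where $\pi_0$ is a
bounded normal representation of $\U(\cM)$, say of degree $d$.

If a projection $e$ has conjugates tending strongly to $0$, then $\phi_0(e^{ite})=1$ for all
$t$, so $\rho_0(e)=0$. By \eqref{eq:small}, the properly infinite part of $\cM$ acts trivially.
We may thus replace $\cM$ by its type II$_1$ part. Let $\Sigma$ be the set of products
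$\prod_{i\le p}\tau_i\prod_{j\le q}\bar\tau_j'$ of tracial states with $p+q\le d$. It is
compact for pointwise convergence.

Consider $\cF=M_n(\C)\otimes D\subseteq\cM$, where $M_n(\C)$ is a unital subalgebra and $D$ is
a finite dimensional unital subalgebra of the center. Each irreducible constituent of
$\pi_0|_{\U(\cF)}$ has a highest weight whose coordinates have absolute values summing to at
most $d$. The normalized trace of each block of $\cF$ extends to a tracial state of $\cM$. So,
by the estimate above, there is $\phi_\cF$ in the convex hull of $\Sigma$ with
$|\phi_0-\phi_\cF|\le C_d/n$ on $\U(\cF)$.

The functions $\phi_0$ and $\phi_\cF$ are conjugation invariant on $\U(\cM)$. They are also
uniformly equicontinuous for the norm $\|\tau(x^*x)\|^{1/2}$. A given unitary can be
approximated by one with finite spectrum, and the traces of its spectral projections by the
traces of projections in $\cF$. So it has conjugates arbitrarily close to $\U(\cF)$ in this
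norm, once $n$ and $D$ are large. Hence $\phi_\cF\to\phi_0$ pointwise. Restricting to $G$ and
using Milman's theorem, we find that the extreme point $\phi_0|_G$ belongs to $\Sigma|_G$.
Each trace in this product is extremal on $\cA$. Otherwise we could split it and obtain a
nontrivial decomposition of $\phi_0$, since the other factors do not vanish near $\1$ and the
unitaries near $\1$ span $\cA$.

Conversely, finitely many distinct extremal traces give II$_1$ factors $\cN_k$, and
$\U(\cA)_0$ has strongly dense image in $\prod_k\U(\cN_k)$. By \cite[Thm.~1.5]{EI16}, the
product of traces in \eqref{eq:char} comes from a factor representation $\pi_0$ with
$\pi_0(\U(\cA)_0)''=\pi_0(G)''$. The factor representation $\psi$ belonging to $\phi_Q$ is
scalar on $\U(\cA)_0$. So $\psi\otimes\pi_0$ generates the factor
$\psi(G)''\,\overline\otimes\,\pi_0(G)''$.
\end{proof}

\begin{cor}\label{EI}
Let $\cA$ be unital. Suppose that $G=\U(\cA)_0$ and $\cA$ has no finite dimensional
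representations, or that $G=\U(\cA)$ and $\cA\cong\cA\otimes\cZ$. Then the indecomposable
characters of $G$ are the functions \eqref{eq:char} with $\phi_Q\in\Hom(G,\T)$. In particular,
if $\tr$ is the trace of $\cZ$, those of $\U(\cZ)$ are
\[ {\det}^k\,\tr^p\,\overline{\tr}{}^{\,q}\qquad(k\in\Z,\ p,q\ge0),\qquad
\text{where }\det(e^{ia})=e^{i\tr(a)}. \]
\end{cor}

\begin{proof}
In the first case $Q$ is abelian. In the second, $\cA$ has no finite dimensional
representations, and $\U(\cA)\to\U(M_3(\cA))$ is a weak homotopy equivalence
\cite[Thm.~2.8]{Ji97}. A factor representation $\psi$ of $Q$ is scalar on $\U(\cA)_0$, where
it is given by a hermitian trace. This trace extends to $M_3(\cA)$, and the fundamental groups
agree. So $\psi|_{\U(\cA)_0}$ extends to a homomorphism $\U(M_3(\cA))_0\to\T$. For
$u,v\in\U(\cA)$, the element $\diag([u,v],\1,\1)$ is the group commutator of
$\diag(u,u^*,\1)$ and $\diag(v,\1,v^*)$, which lie in $\U(M_3(\cA))_0$. Hence
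$[u,v]\in\U(\cA)_0$ and $\psi([u,v])=\1$. Thus $\psi$ has abelian range, and is scalar.
Finally, $\U(\cZ)$ is connected, and its fundamental group is generated by the loop
$t\mapsto e^{2\pi it}\1$ \cite[Thm.~3]{Ji97}.
\end{proof}

\begin{rem}\label{open}
For an arbitrary infinite dimensional simple unital $\cA$, Theorem~\ref{char} shows that the
conjecture of \cite{EI16} holds for $\U(\cA)$ if and only if all indecomposable characters of
$\U(\cA)/\overline{[\U(\cA),\U(\cA)_0]}$ are multiplicative. It would fail if
$\U(\cA)/\U(\cA)_0$ were nonabelian. This group need not embed into $K_1(\cA)$, by a recent
example of Toms \cite{To26}, but we do not know whether it can be nonabelian for simple $\cA$.
\end{rem}

\end{document}
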